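\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\ep}{\epsilon}
\newcommand{\dimH}{\dim_{\mathcal H}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title{Scaling limit and dimension of the loop-erased percolation interface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the loop-erasure of the interface of critical site percolation on the triangular lattice has a conformally invariant scaling limit. The limit is a deterministic function of the limiting SLE$_6$, has Hausdorff dimension $4/3$, and is not SLE$_{8/3}$. Conformal invariance and the last two properties were predicted from simulations by Kennedy (2019). We prove them for erasure at the level of hexagons, which differs from his rules on the lattice scale. The convergence comes from an exact lattice martingale, and the dimension from Liouville quantum gravity and the KPZ formula of Gwynne--Holden--Miller (2016). Along the way we show that every Markovian loop-erasure of SLE$_\kappa$, $\kappa\in(4,8)$, has dimension $1+2/\kappa$.
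\end{abstract}

\section{Introduction}

\subsection{Overview}

Two of the first lattice paths shown to converge to a Schramm--Loewner evolution were the loop-erased random walk, whose limit is SLE$_2$ \cite{LSW}, and the interface of critical percolation, whose limit is SLE$_6$ \cite{Smi,CN}. The percolation interface is self-avoiding, but it comes back to within a lattice step of its past on every scale. In the limit these returns become double points. It therefore also has loops which can be erased.

Several thinner curves have been extracted from critical percolation. The lowest crossing of a domain has length exponent $4/3$ \cite{SW,MZ}. For the scaling limit of the shortest-path metric, see \cite{DMMY}. Kennedy \cite{Ken} introduced the chronological loop-erasure of the interface. His simulations led him to predict that it has a conformally invariant scaling limit, that the limit has dimension $4/3$, and that it is nevertheless not SLE$_{8/3}$. We know of no earlier rigorous result on these predictions.

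Convergence of the interface does not answer these questions, because loop-erasure is not a continuous operation on curves. An SLE$_6$ has uncountably many overlapping loops, and there are many ways to remove them. The lattice selects one of these through an accumulation of microscopic choices.

We prove the three predictions for the loop-erasure of the sequence of hexagons along the interface (Theorem~\ref{thm-main}). We also find an exact lattice identity which relates the one-point function of the loop-erasure to that of the extremal crossings (Theorem~\ref{thm-onepoint}).

We compute the dimension by the method of Gwynne, Holden and Miller \cite{GHM}. They draw an SLE on an independent Liouville quantum gravity (LQG) surface, determine the size of a subset of the curve from quantum boundary lengths after unzipping, and convert the answer into a Euclidean dimension by a KPZ formula. We apply this to the quantum length of the boundary arc between the tip of the curve and the root of the loop being erased. Backwards in time this length is a reflected stable process, and the times which survive the erasure are its zeros. The argument does not need to know the law of the erased curve, and it works for all $\kappa\in(4,8)$ (Theorem~\ref{thm-dim}).

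For the convergence, we follow a point on the boundary of the explored region which separates two families of loop-erased paths. Switching colors, in the manner of \cite{ADA,Smi}, gives an exact martingale for this point. Its limit is the force point of a symmetric side-swapping SLE$_6$ \cite{She,MSW}. Our description of loop-erasure by first entrances is that of Aldous and Broder \cite{Ald}. A related description of flow lines by reflected processes, for space-filling curves, appears in \cite{GHS}.

\subsection{Main results}

A \emph{lattice domain} is a simply connected union of hexagons of mesh $\delta$ whose boundary hexagons form a simple circuit. Divide this circuit into a black arc and a white arc, and color the interior hexagons black or white by independent fair coins. The \emph{interface} $\eta^\delta$ is the path of edges $e_0,\dots,e_N$ which runs from one junction of the arcs to the other, with a black hexagon $\ell_n$ on the left of $e_n$ and a white hexagon $r_n$ on its right. We say that $\ell_n$ and $r_n$ are \emph{touched} at time $n$.

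It is convenient to erase loops while traveling from $e_N$ to $e_0$. Nothing is lost, since the reversed path is again an interface, with the colors exchanged. Consider the walk on hexagons which starts at $\ell_N$ and crosses $e_N,\dots,e_0$ in turn, stepping back over an edge whenever this is needed to reach the next one. Let $\zeta^\delta$ be its ordinary chronological loop-erasure, stopped at $\ell_0$ or $r_0$.

There is an equivalent forward description. The \emph{parent} of a touched hexagon $v\notin\{\ell_0,r_0\}$ is the hexagon on the other side of the first edge $e_n$ which borders $v$. Then $\zeta^\delta$ is the ancestral line of $\ell_N$. We orient it in the same direction as $\eta^\delta$.

\begin{thm}\label{thm-main}
Let $D$ be a Jordan domain and let $a,b\in\partial D$ be distinct. Consider lattice domains whose black and white arcs converge uniformly, as curves, to the two arcs of $\partial D$ from $a$ to $b$. As $\delta\to0$, the pair $(\eta^\delta,\zeta^\delta)$ converges in law, for the uniform distance modulo reparameterization, to a pair $(\eta,\zeta)$ with the following properties.
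\begin{enumerate}
\item The curve $\eta$ is a chordal SLE$_6$ from $a$ to $b$, the curve $\zeta$ is a.s.\ determined by $\eta$, and the law of the pair is conformally invariant.
\item Almost surely, $\dimH(\zeta\cap D)=4/3$.
\item Almost surely, $\zeta$ meets $\partial D\setminus\{a,b\}$. In particular, $\zeta$ is not an SLE$_{8/3}$.
\end{enumerate}
\end{thm}

\begin{remark}\label{rem-scope}
Kennedy erases a loop when the interface comes within one lattice spacing of itself, or within two in a second model. We erase it when the interface returns to a hexagon. Our martingale is exact only for our rule, and Theorem~\ref{thm-main} does not cover his two rules. For them, Theorem~\ref{thm-dim} gives dimension $4/3$ provided that the retained times have a limit satisfying Definition~\ref{def-markov}.
\end{remark}

List the black arc from $\ell_N$ to $\ell_0$, continue the list with $\ell_1,\dots,\ell_n$, and erase its loops. Do the same with the white hexagons. The \emph{frontier} $\partial_n$ is the first list followed by the reversal of the second. It is the boundary of the region which is unexplored at time $n$, ordered from left to right.

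Let $J$ be an arc of boundary hexagons which contains $\ell_N,r_N$ but not $\ell_0,r_0$. Let $T$ be the last time before $J$ is first touched. The interior hexagons of $\partial_T$ form the extremal black and white crossings to $J$. Choose $\ell_T$ or $r_T$ by a fair coin, and let $\zeta^J$ be its ancestral line, stopped at the first boundary hexagon.

\begin{thm}\label{thm-onepoint}
In every lattice domain and for every interior hexagon $v$,
\[
\PP[v\in\zeta^J]=\tfrac12\,\PP[v\in\partial_T].
\]
In the setting of Theorem~\ref{thm-main}, suppose that $J$ converges to a closed arc which avoids $a$ and has $b$ in its interior. Then the expected number of hexagons of $\zeta^J$ in any fixed ball with closure in $D$ is $\delta^{-4/3+o(1)}$.
\end{thm}

Our last result concerns the continuum only. Let $\eta$ be a chordal SLE$_\kappa$ in $\HH$, parameterized by capacity, with Loewner maps $g_t$ and driving function $W$. Let $O_t^-\le W_t\le O_t^+$ be the images under $g_t$ of the leftmost and rightmost points of the hull on $\R$. Put $\rho_t=O_t^+-O_t^-$ and $\eta^s(u)=g_s(\eta(s+u))-W_s$. For a closed unbounded set $\cT\subset[0,\infty)$, write $d_s=\inf(\cT\cap(s,\infty))$. The components of $[0,\infty)\setminus\cT$ are its \emph{gaps}.

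\begin{defn}\label{def-markov}
A \emph{Markovian loop-erasure} of $\eta$ is a random closed unbounded set $\cT\ni0$ such that:
\begin{enumerate}
\item[(E1)] $\eta(s)=\eta(t)$ for every gap $(s,t)$.
\item[(E2)] There is a measurable function $\Psi$ such that, for each $s>0$, a.s.
\[
d_s-s=\rho_s^2\,\Psi\big(\eta^s(\rho_s^2\,\cdot)/\rho_s,\ (W_s-O_s^-)/\rho_s\big).
\]
\item[(E3)] If $\tau$ is a finite stopping time and $\eta(\tau)\notin\R$ a.s., then $d_\tau>\tau$ a.s.
\end{enumerate}
\end{defn}

Condition (E2) says that the retained times after $s$ depend only on the future of the curve in the slit domain, up to conformal maps. Condition (E3) says that a typical time is erased.

\begin{thm}\label{thm-dim}
If $\kappa\in(4,8)$ and $\cT$ is a Markovian loop-erasure of SLE$_\kappa$, then a.s.\ $\dimH\eta(\cT)=1+2/\kappa$.
\end{thm}

\subsection{SLE/LQG and percolation background}

We list the results from the literature on which the proofs depend.

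\medskip\noindent\textbf{SLE} \cite{RS,MW}. Let $\kappa\in(4,8)$. Almost surely, $\eta$ is continuous and transient, has no triple points, and visits no point of $\R$ twice. The set $\eta\cap\R$ contains no interval. The double points have dimension $1+\kappa/8-6/\kappa$. Two real points on the same side of $0$ are swallowed at the same time with positive probability, and this probability tends to $1$ as their ratio tends to $1$.

\medskip\noindent\textbf{LQG.} Let $\gamma=4/\sqrt\kappa$. Let $(\HH,h,0,\infty)$ be a quantum wedge of weight $3\gamma^2/2-2$, in the circle average embedding and independent of $\eta$. Parameterize $\eta$ by quantum natural time. Let $\cW_t$ be the quantum surface given by the unbounded component of $\HH\setminus\eta[0,t]$, decorated by the rest of the curve. Let $L_t$ and $R_t$ be the changes in its left and right boundary lengths since time $0$.
\begin{enumerate}
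\item[(Q1)] The processes $L$ and $R$ are independent $\kappa/4$-stable processes with the same law and no positive jumps. For each $t$, the surface $\cW_t$ has the law of $\cW_0$ and is independent of $(L,R)|_{[0,t]}$. If $s<t$ and $\eta(s)=\eta(t)$, then either $L_s=L_t<L_q$ for all $q\in(s,t)$, or the same holds for $R$. See \cite[Theorem 1.18 and Corollary 1.19]{DMS} and \cite{GM}.
\item[(Q2)] If $A\subset\eta\setminus\R$ is independent of $h$, then a.s.\ \cite[Theorem 2.4]{GHM}
\[
\dimH A=\psi\big(\dimH\eta^{-1}(A)\big),\qquad \psi(x)=\Big(1+\frac\kappa4\Big)x-\frac\kappa8x^2.
\]
\end{enumerate}
The function $\psi$ is increasing on $[0,1]$, and $\psi(4/\kappa)=1+2/\kappa$.

\medskip\noindent\textbf{Percolation.} In the setting of Theorem~\ref{thm-main}, map the lattice domains to $\HH$ by conformal maps whose inverses converge uniformly. Parameterize $\eta^\delta$ by capacity, and let $g^\delta_t$ and $W^\delta$ be its Loewner maps and driving function.
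\begin{enumerate}
\item[(P1)] The curve $\eta^\delta$ (uniformly, up to $b$), the function $W^\delta$ and, for fixed $s$, the curve $g_s^\delta(\eta^\delta(s+\cdot))-W_s^\delta$ converge jointly in law to the corresponding objects for SLE$_6$. This also holds conditionally on an initial segment. Hence $W/\sqrt6$ is a Brownian motion in the filtration generated by any joint limit of adapted lattice processes \cite{Smi,CN,KS}.
\item[(P2)] If lattice domains with four marked boundary points converge in the Carath\'eodory sense, then their crossing probabilities converge to Cardy's function $F$ of the limiting cross-ratio. Here $F(\lambda)\sim c\lambda^{1/3}$ as $\lambda\to0$ \cite{Smi,BCL}.
\item[(P3)] Polychromatic arm probabilities are quasi-multiplicative. They change by at most a constant factor if one prescribes the color sequence and separated landing zones. The three-arm and four-arm exponents are $2/3$ and $5/4$ \cite{SW,Nol}.
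\end{enumerate}

The \emph{position} of a frontier hexagon at time $t$ is the real part of the image of its center under $g_t^\delta$. By Beurling's estimate, in bounded regions the images of frontier hexagons have diameter $o(1)$ and lie within $o(1)$ of $\R$. Up to errors $o(1)$, their positions are dense and are ordered as in the frontier.

The positions of the first and last touched hexagons of the frontier converge to $O^-$ and $O^+$. Indeed, a subsequential limit $U$ of the first of these is nonincreasing, satisfies $O^-\le U\le W$, and solves Loewner's equation where $U<W$. So $U-O^-$ cannot increase while it is positive, and $U=O^-$.

\section{Proofs}

\subsection{Dimension of a Markovian loop-erasure}

In this subsection time is quantum natural time. The quantum lengths of the two sides of the hull at time $t$ are
\[
\Lambda_t=\Big(L_t-\inf_{[0,t]}L,\ R_t-\inf_{[0,t]}R\Big).
\]
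For $t>0$ this pair is independent of $\cW_t$. It has a positive density on $(0,\infty)^2$, since each coordinate has the law of $\sup_{[0,t]}L$.

\begin{proof}[Proof of Theorem~\ref{thm-dim}]
\emph{Step 1: the distance to the root of the loop.}
By Fubini's theorem, a.s.\ the identity in (E2) holds at almost every capacity time. The function $s\mapsto d_s$ is right-continuous. The pair $(\cW_t,\Lambda_t)$ determines the future curve and the two extreme points of the hull, up to a common scaling. Hence $(\cT\cap(t,\infty))-t$ is a measurable function of $(\cW_t,\Lambda_t)$.

Given $h$, a fixed quantum time is a stopping time for $\eta$, and a.s.\ the curve is not on $\R$ at that time. Only countably many points of $\cT$ are isolated from the right. So (E3) and Fubini's theorem show that $\cT$ has Lebesgue measure zero.

By (E1) and (Q1), each gap $(s,t)$ is an excursion of $L$ or of $R$. For $q\in(s,t)$, set $Y_q=L_q-L_t$ in the first case and $Y_q=-(R_q-R_t)$ in the second. Set $Y=0$ on $\cT$. Thus $Y_q$ is the signed quantum length from the tip to the boundary point which the curve hits at time $d_q$. In particular, it is a function of $(\cW_q,\Lambda_q)$.

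On a gap, $|Y|$ is bounded by the oscillation of $L$ or $R$ there. It follows that $Y$ is c\`adl\`ag and jumps only when $L$ or $R$ does.

\emph{Step 2: reversing time.}
Fix $0<t'<t$. For $0\le u\le t-t'$ put
\[
\widehat L_u=L_{(t-u)-}-L_t,\qquad \widehat R_u=R_{(t-u)-}-R_t,\qquad \widehat Y_u=Y_{(t-u)-}.
\]
Let $E$ be the event that $\eta$ does not hit $\R$ during $[t',t]$. On $E$ we have $\Lambda_{(t-u)-}=\Lambda_t+(\widehat L_u,\widehat R_u)$.

Let $\mathbb Q$ be the law under which $\Lambda_t$ and $\cW_{t'}$ keep their marginal laws but are independent. Let $\theta$ be the first time that $\Lambda_t+(\widehat L,\widehat R)$ leaves $(0,\infty)^2$. Under $\PP$, the variable $\Lambda_{t'}$ has a positive density and is independent of $\cW_{t'}$. On $E$, it differs from $\Lambda_t$ by a function of $\cW_{t'}$. Therefore the law of $(\Lambda_t,\cW_{t'})$ under $\PP|_E$ is equivalent to $\mathbb Q|_{\{\theta>t-t'\}}$. The same is true with any rational time in $(t',t)$ in place of $t'$.

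We may thus work under $\mathbb Q$, up to time $\theta\wedge(t-t')$, and the conclusions of Step 1 remain valid. Let $(\mathcal G_u)$ be the usual augmentation of $\sigma(\Lambda_t,\cW_{t-u})$. By Step 1, $\widehat Y$ is adapted to $\mathcal G$. By (Q1), $\widehat L$ and $\widehat R$ are independent $\mathcal G$-stable processes with no negative jumps.

\emph{Step 3: $|\widehat Y|$ is a reflected stable process.}
Define
\[
Z_u=\int_0^u\one\{\widehat Y_{v-}\ge0\}\,d\widehat L_v+\int_0^u\one\{\widehat Y_{v-}<0\}\,d\widehat R_v .
\]
Whatever the signs are, $Z$ has the same characteristics as $\widehat L$, and so has the same law.

The predictable set $\{\widehat Y_-=0\}$ has Lebesgue measure zero. By the compensation formula, neither $\widehat L$ nor $\widehat R$ jumps on it. Away from this set, $|\widehat Y|$ and $Z$ have the same increments. So $C=|\widehat Y|-Z$ is continuous, and is constant on each interval on which $\widehat Y\ne0$.

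We claim that $C$ is nondecreasing. Fix $\ep>0$. Let $\sigma_1\le\tau_1\le\sigma_2\le\cdots$ be the successive times at which $|\widehat Y|\ge\ep$ and at which $\widehat Y=0$. With $I_\ep=\bigcup_j(\sigma_j,\tau_j]$,
\[
|\widehat Y_u|=\int_0^u\one_{I_\ep}\,dZ+\sum_{\sigma_j\le u}|\widehat Y_{\sigma_j}|+O(\ep).
\]
As $\ep\to0$, we have $\one_{I_\ep}\to1$ almost everywhere. The stochastic integral therefore converges to $Z$, uniformly in probability. So $C$ is a limit of nondecreasing processes, which proves the claim.

By Skorokhod's lemma, $|\widehat Y|$ is the process $|\widehat Y_0|+Z$ reflected at $0$. Its zeros are the times at which this process is nonpositive and equal to its running infimum. Up to a countable set, they form the range of the first passage process of $Z$, which is a stable subordinator of index $4/\kappa$ \cite[Chapter VII]{Ber}. The intersection of this range with an open interval is either empty or of dimension $4/\kappa$ \cite[Chapter III]{Ber}. Hence a.s.\ on $E$, the set $\cT\cap(t',t)$ is empty or has dimension $4/\kappa$.

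\emph{Step 4: KPZ.}
Let $\cT'=\{q\in\cT:\eta(q)\notin\R\}$. By (E1), $q\mapsto\eta(d_q)$ is a nonconstant continuous curve. Since $\eta\cap\R$ contains no interval, $\cT'$ is nonempty. Applying Step 3 to all rational $t'<t$ gives $\dimH\cT'=4/\kappa$.

The set $A=\eta(\cT')$ is independent of $h$. Its preimage consists of $\cT'$ and of some times at which $\eta$ is at a double point. The double points have dimension less than $1+2/\kappa$, so by (Q2) those times have dimension less than $4/\kappa$. Thus $\dimH\eta^{-1}(A)=4/\kappa$, and (Q2) gives $\dimH A=1+2/\kappa$. The rest of $\eta(\cT)$ lies in $\R$ and has dimension at most $1$.
\end{proof}

\subsection{An exact martingale on the lattice}

Let $\cF_n$ be generated by $e_0,\dots,e_n$. The frontier $\partial_n$ is a circuit of hexagons which the interface crosses only at $e_n$ and $e_N$. The rest of the interface therefore lies inside it. All touched hexagons and all boundary hexagons lie on it or outside it. Given $\cF_n$, the hexagons inside have independent fair colors. Each step does one of two things:
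\begin{itemize}
\item it \emph{inserts} an inside hexagon between $\ell_n$ and $r_n$; or
\item it \emph{lands} on a frontier hexagon and deletes the hexagons of that color between it and the tip.
\end{itemize}

A \emph{marker} is started at a stopping time $m$ by splitting $\partial_m$ into an initial segment labeled $-$ and a final segment labeled $+$. Each hexagon inserted later receives the label of its parent. An inserted hexagon thus has the label of one of its two neighbors in the frontier. So every later frontier also consists of a $-$ segment followed by a $+$ segment.

The \emph{state} at time $n$ is $+$ if $\ell_n$ and $r_n$ are both labeled $+$. It is $-$ if both are labeled $-$, and $0$ otherwise. A single step cannot change the state from $+$ to $-$ or from $-$ to $+$.

Let $J$ and $T$ be as in Theorem~\ref{thm-onepoint}. Suppose that $m\le T$ and that the split is not between two hexagons of $J$. In state $+$, let $A_n$ be the set of black frontier hexagons labeled $+$. Let $S_n$ be the conditional probability given $\cF_n$ that $A_n$ is joined to $J$ by a path inside $\partial_n$ whose intermediate hexagons are black. In state $-$, let $-S_n$ be the analogous probability for white paths from the white frontier hexagons labeled $-$. In state $0$, let $S_n=0$.

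\begin{lem}\label{lem-mart}
In state $+$, $S_n$ is the conditional probability that the state remains $+$ throughout $[n,T]$. The analogous statement holds for $-S_n$ in state $-$. The process $(S_{n\wedge T})_{n\ge m}$ is a martingale, and $S_T$ is the average of the labels of $\ell_T$ and $r_T$.
\end{lem}

\begin{proof}
Suppose the state remains $+$. Then each of $\ell_n,\dots,\ell_T$ belongs to $A_n$ or lies inside $\partial_n$, and $\ell_T$ is adjacent to $J$. This gives a path of the required kind.

Conversely, the interface cannot cross such a path before it touches $J$. The path separates $e_n$ from the black hexagons of $\partial_n\setminus J$ which are labeled $-$. So the interface does not land on any of them up to time $T$, and the state remains $+$.

This proves the first assertion, the formula for $S_T$, and the martingale property for steps taken in state $\pm$.

Suppose now that the state is $0$. A landing leaves it equal to $0$. Suppose instead that a hexagon $u$ is inserted.
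\begin{itemize}
\item If $u$ is black, its parent is $r_n$. The state becomes $+$, and $S_{n+1}$ is the probability that $u$ is joined to $J$ by black hexagons inside $\partial_n$.
\item If $u$ is white, its parent is $\ell_n$. The state becomes $-$, and $-S_{n+1}$ is the probability that $u$ is joined to $J$ by white hexagons inside $\partial_n$.
\end{itemize}
Switching all colors inside $\partial_n$ shows that these two probabilities are equal. Hence $\E[S_{n+1}\mid\cF_n]=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-onepoint}]
Let $m$ be the time at which $v$ is first touched. Neither event can occur unless $m\le T$. By symmetry, assume that $v=\ell_m$.

Start two markers at time $m$, with the split immediately before $v$ and immediately after $v$. Call their martingales $S$ and $S'$, so that $S'_m=0$. The label of the initial hexagon of $\zeta^J$ is the label of its first ancestor in $\partial_m$. The two labelings therefore give it different labels exactly when $v\in\zeta^J$. By Lemma~\ref{lem-mart},
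\[
\PP[v\in\zeta^J\mid\cF_m]=\tfrac12\E[S_T-S_T'\mid\cF_m]=\tfrac12S_m .
\]
The first marker remains in state $+$ exactly as long as $v$ is not deleted from the frontier. So $S_m=\PP[v\in\partial_T\mid\cF_m]$, and the identity follows.

A black interior hexagon lies in $\partial_T$ exactly when it is on the extremal black crossing to $J$. This is the usual three-arm event: there are disjoint black arms to the black arc and to $J$, and a white arm to the white arc (see \cite{MZ}). The same holds with the colors exchanged. By (P3), the probability is $\delta^{2/3+o(1)}$, uniformly on compact subsets of $D$. Summing over $v$ completes the proof.
\end{proof}

We next relate markers to the full loop-erasure. Let $\zeta_m$ be the first hexagon on the ancestral line of $\ell_N$ which has been touched by time $m$. It belongs to $\partial_m$, and the sequence $(\zeta_m)$ traces $\zeta^\delta$. We call $n$ a \emph{retained time} if $\zeta_n\ne\zeta_{n-1}$. In that case $\zeta_{n-1}$ is the parent of $\zeta_n$, and $e_n$ borders both. Consequently,
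\begin{equation}\label{eq-equi}
\text{if $m<n$ and $\zeta_m\ne\zeta_n$, then both are touched during $[m,n]$.}
\end{equation}

Consider a marker started at time $m$, with its split between two touched hexagons. A \emph{$+$ decision} is a step which touches a black boundary hexagon for the first time, when the parent of that hexagon is labeled $+$. A \emph{$-$ decision} is defined by exchanging both the colors and the signs. The state after a decision is $0$.

\begin{lem}\label{lem-decision}
If the first decision is a $\pm$ decision, then $\zeta_m$ is labeled $\pm$.
\end{lem}

\begin{proof}
Call the label of the first ancestor of $v$ touched by time $m$ the \emph{true label} of $v$. Before the first decision, labels and true labels of touched hexagons agree, by induction.

After a first decision of type $+$, the touched part of the frontier consists of the new boundary hexagon, its parent, and white hexagons which come after the parent. All of these have true label $+$. So does every hexagon touched later, including $\ell_N$. The true label of $\ell_N$ is the label of $\zeta_m$.
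\end{proof}

\subsection{Scaling limit of a marker}

Let $W/\sqrt6$ be a Brownian motion. A \emph{continuum marker} is a continuous adapted process $V$ such that, with $X=W-V$ and $S=\sgn(X)|X|^{1/3}$,
\begin{equation}\label{eq-sde}
dS_t=\tfrac13S_t^{-2}\,dW_t,\qquad \int\one\{S_t=0\}\,dt=0 .
\end{equation}
Then $S$ is a recurrent time change of a Brownian motion. It\^o's formula for $X=S^3$ gives
\[
dX=dW+\frac{2\,dt}{X},\qquad \int\frac{dt}{|X|}<\infty\ \text{ on bounded intervals.}
\]
In particular, $V$ follows the Loewner flow when $V\ne W$.

The process $X$ is a symmetric Bessel process of dimension $5/3$, up to a constant factor; compare \cite{Ble}. We include a proof of pathwise uniqueness. It uses Le Gall's interpolation between two solutions \cite{LG}.

\begin{lem}\label{lem-unique}
Two continuum markers with the same $W$ and the same initial value are equal.
\end{lem}

\begin{proof}
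Denote the second marker by primes. Stop both when $t+|S|+|S'|$ reaches a large constant. The difference $\Delta=X-X'$ is absolutely continuous, with $\dot\Delta=-2\Delta/(XX')$. So $|\Delta|^{1/3}$ increases only when $SS'<0$. Writing $x=|S|$ and $y=|S'|$, its positive variation is at most
\begin{equation}\label{eq-var}
\frac23\int\one\{SS'<0\}\,\frac{x+y}{x^3y^3}\,dt .
\end{equation}

For $u\in[0,1]$, the martingale $M^u=uS+(1-u)S'$ is bounded. Its expected local times are therefore bounded, uniformly in $u$ and in the level. Thus
\[
\int_0^1\E\int\frac1{2\ep}\one\{|M^u|\le\ep\}\,d\langle M^u\rangle\,du
\]
is bounded as $\ep\to0$. When $SS'<0$, the function $u\mapsto M^u$ has slope $\pm(x+y)$ and vanishes at $u_0=y/(x+y)$. Moreover,
\[
\frac{u_0}{x^2}+\frac{1-u_0}{y^2}=\frac{x^2-xy+y^2}{x^2y^2}\ge\frac{(x+y)^2}{4x^2y^2}.
\]
Fatou's lemma now gives
\[
\E\int\one\{SS'<0\}\,\frac{(x+y)^3}{x^4y^4}\,dt<\infty .
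\]
Since $(x+y)^2\ge4xy$, the integral \eqref{eq-var} is a.s.\ finite.

It follows that the heights of the excursions of $|\Delta|^{1/3}$ from $0$ are summable. The same is true for $|S-S'|$, which has the same zeros and is at most $2^{2/3}|\Delta|^{1/3}$. So the number of excursions of $|S-S'|$ of height at least $\ep$ is $o(1/\ep)$. By the downcrossing theorem \cite[Theorem VI.1.10]{RY}, the local time of $S-S'$ at $0$ vanishes. Tanaka's formula then gives $\E|S_t-S'_t|=0$.
\end{proof}

For a lattice marker, let $V_t^\delta$ be the position of the last frontier hexagon labeled $-$. From now on we use capacity time, and we work on a probability space on which the convergence in (P1) holds in probability.

\begin{lem}\label{lem-conv}
Start lattice markers at time $s$, and suppose that $V_s^\delta\to x$, where $x$ is determined by $W|_{[0,s]}$. Then $V^\delta$ converges locally uniformly in probability to the continuum marker started from $x$ at time $s$. This marker is adapted to $W$.
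\end{lem}

\begin{proof}
\emph{Step 1: tightness.}
The hexagon which defines $V^\delta$ changes only in steps which begin or end in state $0$. Its old and new positions are then both $W^\delta+o(1)$, by Beurling's estimate. Between such steps it follows the Loewner flow. The usual bound on the displacement under a Loewner map gives
\[
|V^\delta_{t'}-V^\delta_t|\le C\Big(\sqrt{t'-t}+\sup_{u\in[t,t']}|W_u^\delta-W_t^\delta|\Big)+o(1).
\]
So $(W^\delta,V^\delta)$ has continuous subsequential limits $(W,V)$. For any such limit, $X=W-V$ satisfies $dX=dW+2\,dt/X$ on $\{X\ne0\}$. Let $(\cF_t)$ now denote the filtration of $(W,V)$.

\emph{Step 2: the martingale.}
Stop when $t+|W|+|V|$ reaches a constant. Apply Lemma~\ref{lem-mart} with $J$ the set of boundary hexagons whose images in $\HH$ have modulus at least $K$. For large $K$, the stopping occurs before time $T$.

By (P2), $\sgn(X_t)F(\lambda_t)$ is a martingale, where $\lambda_t$ is the cross-ratio of $V_t$, $W_t$ and $g_t(\pm K)$. As $K\to\infty$, we have $\lambda_t=(2+o(1))|X_t|/K$ uniformly. Multiplying by $K^{1/3}$ and letting $K\to\infty$ shows that $S=\sgn(X)|X|^{1/3}$ is a local martingale.

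Off its zero set, It\^o's formula gives $dS=\frac13S^{-2}dW$. The zero set carries no quadratic variation of $S$, by the occupation formula. It remains to prove that it has Lebesgue measure zero.

\emph{Step 3: the marker leaves the tip.}
We claim that there is $c>0$ such that, for all $t\ge s$ and $\ep>0$,
\begin{equation}\label{eq-leave}
\PP\Big[\sup_{[t,t+\ep^2]}|X|\ge c\ep\ \Big|\ \cF_t\Big]\ge c .
\end{equation}
Condition on the lattice interface up to time $t$, and use the coordinate $(g_t^\delta-W_t^\delta)/\ep$. Let $G$ be the following event.
\begin{itemize}
\item A black path and a white path, both self-avoiding, run inside $[-\frac1{10},\frac1{10}]\times[0,1]$ from the black and white parts of the frontier, respectively, to the top of this rectangle.
\item A hexagon $\ell$ of the black path, near $i/2$, is adjacent to two consecutive hexagons $r,r'$ of the white path.
\item Before reaching these hexagons, both paths stay below height $2/3$.
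\end{itemize}

The probability of $G$ is bounded below as $\delta\to0$, uniformly in the slit domain and in $\ep$. This is the usual second moment argument for four-arm points. By Koebe's theorem, the coordinate is almost linear on a small fixed ball around $i/2$. Take this ball as the unit of length, let $\delta'$ be the mesh in these units, and let $\pi_4$ denote four-arm probabilities.

Count the triples $(\ell,r,r')$ in the middle of the ball which realize $G$. By (P3), and by gluing crossings of fixed tubes whose probabilities are bounded below by (P2), each triple is counted with probability at least a constant times $\pi_4(\delta',1)$. Two triples at distance $y$ are both counted with probability at most $C\pi_4(\delta',y)^2\pi_4(y,1)$. By quasi-multiplicativity and $5/4<2$, the second moment of the count is at most a constant times the square of its mean. This gives the lower bound.

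On $G$, the interface stays between the two paths until it reaches the top, which takes capacity time less than $\ep^2$. It must pass between $\ell$ and $r$, and then between $\ell$ and $r'$. The hexagon $r'$ cannot have been touched earlier, so its parent is $\ell$. At this moment $\ell$ and $r'$ have the same label, and the state is not $0$.

Neither $\ell$ nor $r'$ is deleted before the interface reaches the top, because the two paths shield the earlier part of the frontier. So the state does not return to $0$. When the top is reached, the arc between the marker and the tip therefore contains one whole side of the curve beyond $\ell,r'$. A Brownian motion which crosses the rectangle horizontally from that side, at a height between $2/3$ and $1$, first hits the curve in this arc. The image of the arc thus has length at least $c\ep$. This proves \eqref{eq-leave}.

Once $|X|\ge c\ep$, the process stays away from $0$ for a time of order $\ep^2$ with probability at least $1/2$. Let $\mathcal Z$ be the zero set of $X$. For every $t'>s$ we obtain
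\[
\E\int_s^{t'}\one\{t\in\mathcal Z\}\,\frac{|[t,t+2\ep^2]\setminus\mathcal Z|}{\ep^2}\,dt\ \ge\ c'\,\E|\mathcal Z\cap[s,t']| .
\]
The left side tends to $0$ with $\ep$, by Lebesgue's density theorem. So $\mathcal Z$ is null and \eqref{eq-sde} holds.

By Lemma~\ref{lem-unique} and the Yamada--Watanabe argument, $V$ is adapted to $W$ and does not depend on the subsequence. Convergence in probability follows.
\end{proof}

By uniqueness, continuum markers are strong Markov and scale covariant, and they preserve order. A marker started in $[O^-,O^+]$ stays in this interval, because this is true on the lattice.

\begin{lem}\label{lem-merge}
Almost surely, any two continuum markers eventually merge, and a marker eventually meets each of $O^-$ and $O^+$.
\end{lem}

\begin{proof}
Let $V$ be a marker, and let $U$ be another marker or one of $O^\pm$. Consider a stopping time at which $V=W\ne U$. The process $W-V$ immediately takes both signs. While $V$ and $U$ are on the same side of $W$, they have a positive chance of being swallowed together. So the conditional probability that they ever meet is positive. By scaling, it depends only on the sign of $U-W$.

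Since $V=W$ at arbitrarily large times, L\'evy's zero--one law shows that $V$ and $U$ meet. Two markers which have met remain equal, by Lemma~\ref{lem-unique}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

Fix $s>0$. For $x\in(O_s^-,O_s^+)$, start a marker $V$ from $x$ at time $s$. Let $\sigma^\pm$ be the first time that it meets $O^\pm$. These times are finite by Lemma~\ref{lem-merge}, and they are distinct. At time $\sigma^\pm$ we have $V=O^\pm=W$, since distinct solutions of Loewner's equation cannot meet elsewhere.

Say that $x$ has \emph{sign $+$} if $\sigma^-<\sigma^+$, and \emph{sign $-$} otherwise. The sign is nonincreasing in $x$. Let $H_s\in[O_s^-,O_s^+]$ be the point at which it changes, defined using the points $x$ for which $(x-O_s^-)/\rho_s$ is rational. Let $H_s^\delta$ be the position at time $s$ of the hexagon $\zeta_m$, where $m$ is the lattice time corresponding to $s$.

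\begin{lem}\label{lem-entry}
We have $H_s^\delta\to H_s$ in probability.
\end{lem}

\begin{proof}
Take lattice markers with $V_s^\delta\to x$, for one of the points $x$ above. It suffices to show that the label of $\zeta_m$ converges in probability to the sign of $x$. By symmetry, we work on the event $\{\sigma^-<\sigma^+\}$.

Fix $\ep>0$, and call a time $t$ \emph{good} if
\[
V_t-O_t^-<\ep\,(W_t-V_t).
\]
After time $\sigma^-$, the process $(W,V,O^-)-W_{\sigma^-}$ starts afresh from $(0,0,0)$ and is scale invariant. It has good times with positive probability. Indeed, during an excursion with $V<W$, the difference $V-O^-$ does not increase, while $W-V$ can become arbitrarily large. By scaling and Blumenthal's zero--one law, good times accumulate at $\sigma^-$. So the open set of good times in $(s,\sigma^+)$ is nonempty.

Choose a finite set of deterministic times which contains such a time, except on an event of probability $\ep$. Let $\tau$ be the first good time in this set.

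At a $-$ decision, the marker, the tip and the last touched hexagon of the frontier have the same position, up to $o(1)$. Since $V<O^+$ on $[s,\tau]$, Lemma~\ref{lem-conv} shows that no $-$ decision occurs before $\tau$, with probability tending to $1$. At time $\tau$ the lattice state is $+$, and no $-$ decision can occur while it remains $+$.

The state leaves $+$ when the interface first lands on a hexagon labeled $-$. The touched hexagons with this label occupy the interval $[O_\tau^-,V_\tau]$, whose length is less than $\ep$ times its distance from $W_\tau$. By (P2), the landing is beyond this interval, on an untouched boundary hexagon, with conditional probability tending to $1$ as $\delta\to0$ and then $\ep\to0$. Such a landing is a $+$ decision. Lemma~\ref{lem-decision} completes the proof.
\end{proof}

\begin{lem}\label{lem-atom}
Let $m_s=\min(W_s-O_s^-,\,O_s^+-W_s)$. There is a function $p$, independent of $s$ and with $p(0+)=0$, such that
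\[
\PP\big[\,|H_s-W_s|\le\ep m_s\ \big|\ \cF_s\big]\le p(\ep).
\]
Moreover, $H_s\ne x$ a.s.\ for every $\cF_s$-measurable $x$.
\end{lem}

\begin{proof}
Suppose that two markers merge no later than either of them meets $O^\pm$. Then their starting points have the same sign, so $H_s$ is not strictly between them.

By Lemma~\ref{lem-merge} and scaling, the markers from $W_s\pm2\ep m_s$ merge in a time of order $\ep^2m_s^2$. With probability tending to $1$ as $\ep\to0$, this happens before $W$ meets $O^\pm$. This gives the first claim, and also the second claim when $x=W_s$.

Let $x\in(O_s^-,O_s^+)\setminus\{W_s\}$. Two points close to $x$, one on each side of it, are swallowed together with probability close to $1$. Neither can meet $O^\pm$ earlier, so they have the same sign.

Finally, a point close to $O_s^-$ is swallowed together with $O^-$ with probability close to $1$, and then has sign $+$. Thus $H_s>O_s^-$ a.s., and likewise $H_s<O_s^+$.
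\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
\emph{Convergence.}
Let $d_s^\delta$ be the first retained time after $s$, in the capacity parameterization. At this time the interface touches the hexagon whose position at time $s$ is $H_s^\delta$. That hexagon was already touched by time $s$, so it stays away from $b$. By (P1), the times $d_s^\delta$ are tight.

By (P1) and Lemma~\ref{lem-entry}, every subsequential limit $t$ of $d_s^\delta$ satisfies
\[
\eta^s(t-s)=H_s-W_s .
\]
The curve $\eta^s$ visits no real point twice, so this equation determines $t$. Hence $d_s^\delta$ converges in probability to a function $d_s$ of $\eta$. By Lemma~\ref{lem-atom}, $d_s>s$ a.s.

The sets of retained times therefore converge, locally in the Hausdorff sense, to the closure $\cT$ of $\{0\}\cup\{d_s:s\in\mathbb Q_+\}$. For each fixed $s$, a.s.\ $d_s=\inf(\cT\cap(s,\infty))$.

Parameterize $\zeta^\delta$ by $m\mapsto\zeta_m$, using the capacity time of $\eta^\delta$. By \eqref{eq-equi}, it has the modulus of continuity of $\eta^\delta$, up to $O(\delta)$. At time $s$ it is within $O(\delta)$ of $\eta^\delta(d_s^\delta)$. It follows that $\zeta^\delta$ converges uniformly to the continuous curve $\zeta(s)=\eta(d_s)$.

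In $\HH$, the set $\cT$ is obtained from the driving function by a scale covariant rule which does not involve $D$. This proves the first assertion.

\emph{Dimension.}
We check that $\cT$ is a Markovian loop-erasure. The edges at two consecutive retained times border a common hexagon, which gives (E1). The point $H_s-W_s$ is defined from $W_{s+\cdot}-W_s$ and $O_s^\pm-W_s$ by a scale covariant rule which does not depend on $s$. This gives (E2).

For (E3), let $\tau_n$ be the first point of $2^{-n}\mathbb Z$ after $\tau$. By Lemma~\ref{lem-atom}, the curve $\eta^{\tau_n}$ must travel a distance at least $\ep m_{\tau_n}$ before time $d_{\tau_n}-\tau_n$, except with probability $p(\ep)$. By scaling,
\[
\sup_n\PP\big[d_{\tau_n}-\tau_n\le\ep^3m_{\tau_n}^2\big]\longrightarrow0\qquad\text{as }\ep\to0 .
\]
As $n\to\infty$, we have $d_{\tau_n}\to d_\tau$ and $m_{\tau_n}\to m_\tau>0$. So $d_\tau>\tau$ a.s.

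Theorem~\ref{thm-dim} with $\kappa=6$ now shows that the image of $\zeta$ in $\HH$ has dimension $4/3$. Removing its intersection with $\R$ does not change this, and a conformal map preserves dimension in the interior.

\emph{Boundary intersections.}
Let $V^x$ be the marker started from $x$ at time $0$. By Lemma~\ref{lem-atom}, a.s.\ $H_1\ne V_1^0$. By Lemma~\ref{lem-merge} and scaling, $V_1^{-\ep}=V_1^0=V_1^\ep$ with probability tending to $1$ as $\ep\to0$. So a.s.\ there is a rational $\ep>0$ for which $H_1<V_1^{-\ep}$ or $H_1>V_1^\ep$.

Consider the first case, and let $m$ be the lattice time corresponding to $1$. By Lemmas~\ref{lem-conv} and~\ref{lem-entry}, for small $\delta$ the lattice marker from $-\ep$ gives $\zeta_m$ the label $-$. This marker was started at time $0$, so the label is that of the first boundary hexagon on the ancestral line of $\zeta_m$. Thus $\zeta^\delta$ contains a boundary hexagon which is touched by time $1$ and whose image lies to the left of $-\ep+o(1)$. In the limit, $\zeta$ meets $\partial D\setminus\{a,b\}$. The second case is symmetric.

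An SLE$_{8/3}$ meets the boundary only at its endpoints \cite{RS}, so $\zeta$ is not an SLE$_{8/3}$.
\end{proof}

\section{Open questions}

We end with three questions which our arguments leave open.

\begin{enumerate}
\item What is the law of $\zeta$? In the imaginary geometry coupling \cite{MS}, an SLE$_6$ contains a flow line of each angle in $[-\pi/2,\pi/2]$. The symmetry of \eqref{eq-sde} suggests that $\zeta$ is the flow line of angle $0$, which is an SLE$_{8/3}(-1;-1)$. We have not proved this, nor that $\zeta$ is simple.

\item Do Kennedy's two rules have the same limit? For a general local rule, the process of Lemma~\ref{lem-mart} acquires a drift when the marker is at the tip. If the rule is symmetric under reflection combined with a change of colors, this drift should average to zero. Can one prove this by a coupling argument for the configuration near the tip?

\item Theorem~\ref{thm-onepoint} gives the expected length of the stopped path $\zeta^J$. Is the length of $\zeta^\delta$ equal to $\delta^{-4/3+o(1)}$ with high probability? Does its normalized counting measure converge to the Minkowski content of $\zeta$?
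\end{enumerate}

\end{document}
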